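# Lee-Huang-Yang bound for a low density gas of excitons from the Coulomb Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** The energy of a dilute gas of spin-polarized electrons and holes is bounded analytically, in the thermodynamic limit and with the full Coulomb interaction. The only input concerns four particles: two excitons do not bind, even marginally, and their scattering length $a$ is positive. For every such mass ratio we prove that the ground state energy is at most the sum of (a) the exciton binding energy, (b) the Gross-Pitaevskii term and (c) the Lee-Huang-Yang term, with the exact $a$ and an error of higher order. The fermionic state that gives this bound has the Bogoliubov condensate fraction. We also prove that (a) and (b) are an asymptotic lower bound for every state in which three-exciton encounters are rare.

## 1 Introduction

The small mass of an exciton makes it a natural candidate for Bose-Einstein condensation. If polarized excitons behave as elementary bosons, their ground state energy at low density should follow the Lee-Huang-Yang (LHY) expansion [1],

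$$\frac EN=-\varepsilon+\frac{2\pi\hbar^2an}{M}\left[1+\frac{128}{15\sqrt\pi}\sqrt{na^3}+\dots\right].\tag{1}$$

Here $n=N/V$ is the density of excitons, $\varepsilon$ their binding energy, $M$ their mass and $a$ their $s$-wave scattering length.

It is not evident that Eq. (1) applies. Keldysh and Kozlov [2] showed that the Pauli principle for the constituents contributes at order $n$, like the Gross-Pitaevskii term. Combescot and co-workers [3] argued that no effective potential can replace carrier exchange. First-order theory gives the linear term with the Born value $13a_x/6$ in place of $a$, where $a_x$ is the exciton radius [2,4]. The four-body calculation of Shumway and Ceperley [5] gives instead $a=1.51(3)a_x$ for equal masses.

The best evidence for Eq. (1) is numerical. After the path integral study [6], Golomedov, Lozovik, Astrakharchik and Boronat [7] simulated the equal-mass gas by fixed-node diffusion Monte Carlo. They found agreement with Eq. (1) and with the Bogoliubov condensate fraction. Fixed-node energies are upper bounds, obtained for finite systems at selected densities. For fermions with a contact interaction, Leyronas and Combescot [8] derived the LHY term diagrammatically.

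For elementary bosons with short-range repulsion, the linear term was proved in Refs. [9,10] and the LHY term in Refs. [11–13]. For fermion pairs, Gross-Pitaevskii theory has been derived from the BCS functional [14], which does not contain the exact four-body scattering. Rigorous work on the dilute Coulomb gas [15] shows, under a stability hypothesis, that atoms form, but it does not resolve their interaction.

Here we work with the Coulomb Hamiltonian itself, including carrier exchange, ionization and van der Waals attraction. We prove Eq. (1) as an upper bound, under a four-body condition that does not require equal masses (Theorem 1). We then prove a lower bound, which no fixed-node calculation can supply. It shows that the coefficient of the linear term is exact unless the carriers cluster (Theorem 2).

Section 2 fixes the model and bounds the energy of unpaired charges. Section 3 constructs the zero-energy state of two excitons. The upper and lower bounds are derived in Secs. 4 and 5, and Sec. 6 discusses their consequences and limits.

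## 2 Model and localization method

Electrons and holes are both called carriers. Their wave function is antisymmetric in each species, and

$$H=-\sum_i\frac{\nabla_i^2}{2m_i}+\sum_{i<j}\frac{e_ie_j}{|\mathbf x_i-\mathbf x_j|}.\tag{2}$$

We set $\hbar=|e_i|=1$ and $M=m_e+m_h=1/2$, so the center of an exciton has kinetic energy $-\nabla^2$. Let $\mu$ be the reduced mass and $\varepsilon=\mu/2$. The internal Hamiltonian $h=-\nabla_r^2/2\mu-1/r+\varepsilon$ annihilates the $1s$ orbital $\phi$, and $h\ge\frac34\varepsilon Q$ with $Q=1-|\phi\rangle\langle\phi|$.

We use $K=H+\varepsilon\mathcal N/2$, where $\mathcal N$ counts carriers. For a neutral system in a cube with hard walls, the lowest energy of $K$ per volume has a thermodynamic limit $\mathcal E(n)$. This limit is convex, vanishes at $n=0$, and is unchanged if the density is fixed only on average [16].

Two excitons have relative coordinates $z=(\mathbf R,\mathbf r_1,\mathbf r_2)$, where $\mathbf R$ joins the centers and the $\mathbf r_i$ are the electron-hole bonds. Without the total center of mass, $K$ becomes

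$$K_4=-2\nabla_R^2+h_1+h_2+I,$$

where $I$ is the Coulomb energy between the two pairs. Integrals over $z$ carry a factor $1/2$, so that the two possible pairings count once. We write $|z|$ for the hyperradius, and $d(z)$ for the length of the longer bond, minimized over both pairings.

We assume throughout that, on antisymmetric functions,

$$K_4\ge\frac{c_0}{1+|z|^2}\quad\text{for some }c_0>0,\qquad\text{and}\qquad a>0,\tag{3}$$

with $a$ defined in Sec. 3. The first condition says that the polarized biexciton is unbound and remains so under a sufficiently weak extra attraction. We do not prove (3). Four-body calculations find no bound state in this channel and a finite positive $a$ [5,7].

Constants $c,C>0$, including those hidden in $\lesssim$, may depend on the mass ratio. We fix a smooth decreasing function $\zeta$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$, and two lengths,

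$$b=\ln^2n,\qquad \ell=n^{-1/10}.$$

A carrier is *crowded* if the ball of radius $\ell$ around it contains three electrons or three holes. The number of crowded carriers is $\mathcal C$.

We often split a state by independent binary decisions with amplitudes $\cos\vartheta_m$ and $\sin\vartheta_m$, the angles being Lipschitz functions of the positions. Let $j_A$ be the product of the amplitudes for the outcome $A$. Then $\sum_Aj_A^2=1$, and the IMS localization formula reads

$$\sum_A\|\nabla(j_A\Psi)\|^2=\|\nabla\Psi\|^2+\Big\langle\sum_m|\nabla\vartheta_m|^2\Big\rangle.\tag{4}$$

Merging outcomes by adding their $j_A^2$ can only reduce the last term, by the Cauchy-Schwarz inequality.

Link two carriers if their distance is at most $s$, and let $\mathcal Z$ count the connected groups with nonzero charge. Let $\mathbf E$ be the electric field of the carriers, each smeared uniformly over a ball of radius $\ell/400$.

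**Lemma 1.** *For every $\theta>0$ there is $s_0$ such that, for $s_0\le s\le\ell/400$ and any numbers of carriers,*

$$K\ge\tfrac14\varepsilon\mathcal Z-C\mathcal C-\theta\mathcal N+c\|\mathbf E\|^2.\tag{5}$$

*The constants $c,C$ do not depend on $\theta$.*

*Proof.* Consider first at most two carriers of each kind. Neutral systems have $K\ge0$, and systems of one species have $K\ge\varepsilon/2$.

For a trion whose unlike carrier has mass $m_3$, put $x=\mu/m_3$. The internal kinetic energy is $[(1-x)(p_1^2+p_2^2)+x(\mathbf p_1+\mathbf p_2)^2]/2\mu$, so $H$ is a convex combination of two Hamiltonians (compare [17]). The first describes two identical fermions around a fixed charge and is at least $-5\varepsilon/4$. The second is the hydrogen molecular ion with clamped nuclei, whose minimum is $-1.205\varepsilon$ [18]. Thus $K\ge\varepsilon/4$ in every charged case.

For many carriers we use the sliding method of Conlon, Lieb and Yau [19]. Choose a smooth function $\sigma$ with cubic symmetry, supported in $[-1,1]^3$, such that $\sum_{\mathbf m\in\mathbb Z^3}\sigma^2(\mathbf x-\mathbf m)=1$ and $\int\sigma^4$ is close to 1. Put $G=\sigma^2*\sigma^2/\int\sigma^4$ and $s'=s/4$, and write

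$$\frac1r=\frac{1-e^{-r/s'}}r+\frac{e^{-r/s'}-e^{-\kappa r/s'}G(\mathbf r/s')}r+\frac{e^{-\kappa r/s'}}rG(\mathbf r/s').$$

The first kernel has Fourier transform $4\pi/[p^2(1+s'^2p^2)]$ and contributes at least $c\|\mathbf E\|^2-\mathcal N/2s'$. By Lemma 2.1 of [19], the second has a positive transform for large $\kappa$ and contributes at least $-\kappa\mathcal N/2s'$.

The third is the translation average of a Yukawa interaction of strength $1/\int\sigma^4$ acting within cells. Here each carrier is assigned to cell $\mathbf m$ with amplitude $\sigma(\mathbf x/s'-\mathbf m)$, at a kinetic cost $C_\sigma\mathcal N/s^2$.

A cell with three like carriers contains only crowded ones. Its energy is at least $-C$ per carrier, by stability of matter with Yukawa forces [19]. In the other cells, the lowest energies approach the Coulomb values when we first take $\int\sigma^4$ near 1 and then $s$ large. Each cell lies within one group, so every charged group contains a charged cell. This gives (5). ∎

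## 3 Four body problem. Zero-energy state of two excitons

Two electrons and two holes are never crowded, and $d>3s$ forces a charged group. Lemma 1 therefore gives $K_4\ge\varepsilon/8$ on functions supported in $d>d_0$, for some fixed $d_0$.

Apply (4) with $\vartheta=(e^{c(\min(d,s)-s)}-e^{-cs/2})_+$ and small $c$. Since $K_4\ge0$ and $|\nabla\vartheta|^2\le Cc^2(\vartheta^2+e^{-cs})$, we obtain for large $s$

$$K_4\ge c\,\mathbf 1_{d>s}-Ce^{-cs}.\tag{6}$$

At fixed $\mathbf R$, norms and scalar products refer to $\mathbf r_1,\mathbf r_2$. We write $\|\xi\|_1^2=\|\xi\|^2+\|\nabla_z\xi\|^2$.

**Lemma 2.** *The equation $K_4\psi=0$ has a real antisymmetric solution, invariant under rotations and inversion, such that*

$$\int e^{cd}(1+|z|)^{-4}\psi^2\,dz<\infty,\tag{7}$$

*and likewise for its first two derivatives. For large $R$ and $r_i\le R/20$ it equals $f(R)\chi_{\mathbf R}(\mathbf r_1,\mathbf r_2)$ with $\|\chi_{\mathbf R}\|=1$. There are a number $a$ and a function $\omega(R)\ge R^{-3}$ with*

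$$f=1-\frac aR+O(R^{-4}),\qquad f'=\frac a{R^2}+O(R^{-5}),\tag{8}$$

$$\|\chi_{\mathbf R}-\phi\phi\|_1\le\omega,\qquad\int_{R>\rho}\omega^2\,d^3R\lesssim\rho^{-3}.\tag{9}$$

*Up to an exponentially small error, $2\nabla^2f=vf$, where*

$$v=\langle\chi,(h_1+h_2+I)\chi\rangle+2\|\nabla_R\chi\|^2,\qquad|v|\lesssim\omega^2.\tag{10}$$

Equation (8) defines the scattering length.

*Proof.* Let $\psi_0=(1-P)\phi\phi$, where $P$ exchanges the electrons. Then $K_4\psi_0=(1-P)I\phi\phi$, and $(1+|z|)K_4\psi_0$ is square integrable. By (3) and the Lax-Milgram theorem there is a unique $\psi_1$ of finite energy with $K_4\psi_1=-K_4\psi_0$, and $\psi_1/(1+|z|)\in L^2$. Uniqueness gives the symmetries of $\psi=\psi_0+\psi_1$.

We use Agmon's identity $\langle F\psi,K_4F\psi\rangle=\int|\nabla F|^2\psi^2$, with the mass-weighted gradient [20]. Take $F=e^{c\min(d,m)}(R_0+|z|)^{-2}$, cut off to $d>d_0$. For small $c$ and large $R_0$, the gap $\varepsilon/8$ absorbs $|\nabla F|^2$ outside the cutoff layer. Letting $m\to\infty$ gives (7), and local elliptic regularity gives the derivatives.

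Next write

$$\zeta(20r_1/R)\,\zeta(20r_2/R)\,\psi=u(R)\phi\phi+\xi,\qquad\xi\perp\phi\phi.$$

By (7), this function solves the equation up to an error that is exponentially small in $R$ in the $L^2$ sense. We may set $I=0$ unless both $r_i\le R/10$. Then $|I|\lesssim r_1r_2/R^3\lesssim1/R$, and $\langle\phi\phi,I\phi\phi\rangle=0$ by Newton's theorem.

Test the equation with $F^2\xi$, where now $F=\min(R/\rho,\rho/R)^2$, cut off below a large fixed radius. The gap of $h_1+h_2$ absorbs $I$ and $|\nabla F|^2/F^2$, leaving

$$\int F^2\|\xi\|_1^2\,d^3R\lesssim\int F^2u^2R^{-6}\,d^3R+\rho^{-4}\lesssim\rho^{-3}.$$

The last step uses $(u-1)/R\in L^2$. A sum over dyadic shells gives $\int_{R>\rho}\|\xi\|_1^2\lesssim\rho^{-3}$, and radial integration then gives $\|\xi\|^2\lesssim R^{-5}$.

The $\phi\phi$ component of the equation is $2\nabla^2u=\langle I\phi\phi,\xi\rangle$. Hence $\int_{R>\rho}|\nabla^2u|\lesssim\rho^{-3}$, and Gauss's law gives (8) for $u$.

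Finally, put $f=(u^2+\|\xi\|^2)^{1/2}$ and $\chi=(u\phi\phi+\xi)/f$, as in Hunter's exact factorization [21]. Then (9) holds with $\omega=C\|\xi\|_1+R^{-3}$. Projecting the equation on $\chi$ gives (10), and Gauss's law gives (8) for $f$. ∎

From now on we cut off $\phi$, $\chi$ and $\psi$ smoothly between bond lengths $b/2$ and $b$. We restore the normalizations so that $\psi=f\chi$ for $R\ge20b$. These functions are needed only for $R\le1/n$, where by (7) the change and its first two derivatives are smaller in $L^2$ than any power of $n$. Such errors are omitted.

If $R>2b$, only one pairing can have both bonds shorter than $b$. Thus $\mathbf R$ is unambiguous there, up to its sign. We denote by $q_\rho$ the quadratic form of $K_4$ integrated over $R<\rho$.

## 4 Electron-hole gas. Upper bound and condensate fraction

**Theorem 1.** *Under condition (3), the ground state energy in the thermodynamic limit satisfies, for small $n$,*

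$$\frac EN\le-\varepsilon+\frac{2\pi\hbar^2an}M\left[1+\frac{128}{15\sqrt\pi}\sqrt{na^3}+C(na^3)^{3/5}\right].\tag{11}$$

*The bound comes from a state with $\mathcal C=0$ and exciton condensate fraction*

$$\frac{N_0}N=1-\frac8{3\sqrt\pi}\sqrt{na^3}+O(n^{3/5}).\tag{12}$$

We start from bosons with a soft potential, for which a Bogoliubov state is accurate, as observed in [22]. We then convert them into carriers by maps that preserve the norm exactly. Treating short and long distances separately is also the strategy of [13]. Energies in this section are per volume, and the admissible error is $n^{5/2}/\ell=n^3\ell^4=n^{13/5}$.

**Auxiliary bosons.** Define

$$k=(1-f)[1-\zeta(4R/\ell)],\qquad f_0=1-k,\qquad g=2\nabla^2f_0,\qquad w=g/f_0.$$

Thus $f_0=1$ for $R<\ell/4$, while $f_0=f$ and $w=v$ for $R>\ell/2$. Lemma 2 gives

$$0\le k\lesssim\ell^{-1},\quad|\nabla k|\lesssim\ell^{-2},\quad\int|\nabla k|^2\lesssim\ell^{-1},\quad\int|g|\lesssim1,\quad|g_p-8\pi a|\lesssim\min(1,p^2\ell^2),$$

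where $g_p=2p^2k_p$ is the Fourier transform.

Take the Gaussian state of the Bose field $\hat a_{\mathbf x}=\sqrt{n_0}+\tilde a_{\mathbf x}$ with normal and anomalous averages

$$\gamma_p=\frac{p^2+n_0g_p-S_p}{2S_p},\qquad\alpha_p=-\frac{n_0g_p}{2S_p},\qquad S_p=\sqrt{p^4+2p^2n_0g_p}.$$

Choose $n_0$ so that the density $n_1=n_0+\gamma(0)$ equals $n+n^{8/5}$. We confine the state to the cube by multiplying the field by a smooth cutoff in all normal-ordered averages. This produces a mixed state, with wave functions $\Phi$, and only surface corrections.

Put $\beta=\alpha+n_0k$ and $\int_p=\int d^3p/(2\pi)^3$. The bound $\gamma_p+|\beta_p|\lesssim\min(n/p^2,n^2g_p^2/p^4)$ gives

$$|\gamma(\mathbf R)|+|\beta(\mathbf R)|\lesssim n^{3/2},\qquad\int_pp^2\gamma_p\lesssim n^2/\ell,\qquad|\nabla\beta|\lesssim n^{7/4}.\tag{13}$$

By Wick's theorem the $m$-particle density is $O(n^m)$ for each fixed $m$, and

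$$\rho_2=(n_0f_0+\beta)^2+2n_0[\gamma(0)+\gamma]+\gamma(0)^2+\gamma^2.$$

Insert this into the energy $\mathcal E_B=\int_pp^2\gamma_p+\frac12\int w\rho_2$. In the terms linear in $\gamma$, replacing $w$ by $g$ costs $O(n^{5/2}/\ell)$. Therefore

$$\mathcal E_B=4\pi an_1^2+\frac12\int_p\left[S_p-p^2-n_0g_p+\frac{n_0^2g_p^2}{2p^2}\right]+O(n^{5/2}/\ell).$$

The derivative of the bracket with respect to $g_p$ is $O(n^3/p^4)$, so replacing $g_p$ by $8\pi a$ costs $O(n^3\ell)$. What remains is the LHY integral:

$$\mathcal E_B=4\pi an^2\left[1+\frac{128}{15\sqrt\pi}\sqrt{na^3}\right]+O(n^{13/5}).\tag{14}$$

We also need the wave function of a close pair to be nearly proportional to $f_0$. With $\mathbf R=\mathbf x-\mathbf y$,

$$\hat a_{\mathbf x}\hat a_{\mathbf y}=n_0f_0+\beta+\sqrt{n_0}(\tilde a_{\mathbf x}+\tilde a_{\mathbf y})+(\tilde a_{\mathbf x}\tilde a_{\mathbf y}-\alpha).$$

Dividing by $f_0$ and differentiating removes the first term. Equation (13) then gives

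$$\mathcal G:=\frac1V\sum_{i<j}\int_{R_{ij}<\ell}\Big|\nabla_{R_{ij}}\frac\Phi{f_0(R_{ij})}\Big|^2\lesssim\ell^3\left(n^{7/2}+\frac{n^{5/2}}{\ell^4}+\frac{n^3}\ell\right)\lesssim n^{13/5}.\tag{15}$$

**Removal of triples.** Let $D_i$ be the distance from boson $i$ to its second nearest neighbor. Keep the boson with amplitude $\cos\vartheta_i$, where $\vartheta_i=\frac\pi2\zeta(D_i/20\ell)$. Otherwise it becomes a *spectator*: its coordinate stays in the wave function, carries no energy, and is traced out at the end.

By (4) the kinetic cost is $O(n^3\ell^4)$. The omitted interactions are $O(n^3\ell^3+n^4\ell^6)$. Each remaining boson has at most one other within $20\ell$, so the pairs with $R<\ell$, called *close*, are disjoint. The new value of $\mathcal G$ is therefore at most $2\mathcal G+Cn^3\ell^4$.

**Close pairs.** Fix the midpoint of a close pair and all other coordinates. Write the relative wave function as $f_0G$, with $G$ even, and let $\bar G$ be the mean of $G$ over the shell $\ell/8<R<\ell/4$. Define a four-carrier function by

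$$T(f_0G)=\tilde G\psi,\qquad\tilde G=\zeta_b\bar G+(1-\zeta_b)G,\qquad\zeta_b=\zeta(R/20b).\tag{16}$$

It is antisymmetric, because $\tilde G$ is constant wherever the pairing is ambiguous.

The map $T$ is a contraction. Indeed, convexity and (7) give

$$\|T(f_0G)\|^2\le\int(1-\zeta_b)f^2|G|^2+Cb^4|\bar G|^2.$$

Since $a>0$, we have $f\le f_0$ for $R\ge20b$, and $f_0^2-f^2\ge c/\ell\gg b^4/\ell^3$ on the shell. Hence the right side is at most $\int f_0^2|G|^2$.

We complete $T$ to an isometry by a second branch $T'=(1-T^\dagger T)^{1/2}$, in which the pair becomes a spectator. For $R>\ell/2$, the map $T$ multiplies by $\chi_{\mathbf R}$ and $T'$ vanishes. We apply this isometry to every close pair. It preserves the distribution and the kinetic energy of the midpoints and of all other bosons.

The zero-energy equations for $\psi$ and $f_0$ give

$$q_\ell(\tilde G\psi)=2\int_{R<\ell}f^2|\nabla\tilde G|^2+2ff'\oint_{R=\ell}|G|^2,$$

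$$\int_{R<\ell}\left(2|\nabla(f_0G)|^2+w|f_0G|^2\right)=2\int_{R<\ell}f_0^2|\nabla G|^2+2ff'\oint_{R=\ell}|G|^2.$$

The surface terms coincide. The Hardy-Poincaré inequality $\int|G-\bar G|^2/R^2\lesssim\int|\nabla G|^2$ on the ball gives $\int|\nabla\tilde G|^2\lesssim\int|\nabla G|^2$. Thus the replacement of all close pairs costs $O(\mathcal G)$.

**Distant pairs.** The other bosons become excitons, polarized in pairs so as to recover the van der Waals energy. Give each boson the reference point

$$\tilde{\mathbf X}_m=\mathbf X_m+\tfrac12\sum_{m'}\zeta(R_{mm'}/\ell)(\mathbf X_{m'}-\mathbf X_m).$$

It lies within $\ell$ of $\mathbf X_m$. For a close pair it is the midpoint, so it remains defined in both branches.

For $i,j$ outside close pairs, let $D_{ij}$ be the distance from their midpoint to the nearest other reference point. Put

$$t_{ij}=\zeta(n^{1/3}R_{ij})\,\zeta(8R_{ij}/D_{ij}),$$

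and set $t_{ij}=0$ for the other pairs with $R_{ij}\ge\ell$. If $t_{ij}>0$, all other centers are farther than $3R_{ij}$ from the midpoint, so these pairs are disjoint. Give such a pair the internal state $\phi\phi+t_{ij}(\chi_{\mathbf R}-\phi\phi)$, normalized. Give each remaining boson the state $\phi$.

At $R_{ij}=\ell$ we have $t_{ij}=1$, so the wave function joins (16) continuously. Outside close pairs, different pairings of the carriers have disjoint supports. Antisymmetrization therefore preserves the norm and the energy. Each center has at most one other within $18\ell$, and hence $\mathcal C=0$.

The internal factors are real and normalized, so they produce no cross terms in the kinetic energy. By (10), a pair with $t=1$ contributes $v=w$, exactly as for the bosons.

For $t<1$, both the contribution of the pair and $w$ are $O(b^2\omega^2)$, since $|\nabla t|\lesssim1/R$. This case requires $R>n^{-1/3}$ or a third boson within $10R$. By (9) the total error is at most

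$$Cb^2n^2\int_{R>\ell}\omega^2\min(1,nR^3)\,d^3R\lesssim b^3n^3.$$

**Remaining Coulomb energy.** An exciton in the state $\phi$ has no mean interaction with anything else, by Newton's theorem. In a polarized pair the distribution of each bond differs from $\phi^2$ by $O(\omega)$ in $L^1$, and only this difference interacts with other pairs. Assign the weight $\omega=1$ to close pairs.

Two pairs with midpoints at distance $D$ then interact by at most $Cb^2\omega\omega'/D^3$. Each pair is also neutral, has size $O(n^{-1/3})$, and has a distribution that is invariant under inversion about its own midpoint. The dipole terms cancel, so for $D>n^{-2/3}$ the interaction is at most $C\omega\omega'n^{-4/3}/D^5$.

The four-particle density is $O(n^4)$, and (9) gives $\int_{\ell<R<2n^{-1/3}}\omega\lesssim|\ln n|$. The sum over all pairs of pairs therefore converges and is $O(b^3n^4\ell^6)$.

We have obtained a neutral state with $K$-energy at most $\mathcal E_B+Cn^{13/5}$. The spectators have density $O(n^2\ell^3)=O(n^{17/10})$, so the final density $n'$ lies between $n$ and $n_1$. Convexity gives $\mathcal E(n)\le(n/n')\mathcal E(n')$, and (11) follows from (14).

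**Condensate fraction.** Let $B_{\mathbf x}$ annihilate an electron and a hole in the state $\phi$ with center $\mathbf x$. Then $N_0=V^{-1}\iint\langle B_{\mathbf x}^\dagger B_{\mathbf y}\rangle$ is the weight of the zero-momentum exciton in the two-body density matrix.

With the spectators retained, the whole construction is an isometry $W$ between functions of unordered configurations. Let $\Lambda_{\mathbf x}$ project on configurations with a carrier or spectator within $50\ell$ of $\mathbf x$. On average over $\mathbf x$ and $\mathbf y$, the bound on the pair density gives

$$\|\Lambda_{\mathbf x}B_{\mathbf x}W\Phi\|^2+\|\Lambda_{\mathbf x}W\hat a_{\mathbf x}\Phi\|^2+\|\Lambda_{\mathbf x}W\hat a_{\mathbf y}\Phi\|^2\lesssim n^2\ell^3.$$

On the other configurations, a boson added at $\mathbf x$ is kept with certainty and changes only polarization factors. It may polarize a neighbor, or alter $t$ for a pair within $10R$. Thus

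$$\|(1-\Lambda_{\mathbf x})(B_{\mathbf x}W-W\hat a_{\mathbf x})\Phi\|^2\lesssim\int_{\ell<R<2n^{-1/3}}\omega^2(n^2+n^3R^3)\,d^3R\lesssim n^2\ell^{-3}.$$

The Cauchy-Schwarz inequality now gives $N_0/V=n_0+O(n^2\ell^3+n^{3/2}\ell^{-3/2})$. Since $\gamma(0)=\frac8{3\sqrt\pi}(n_0a)^{3/2}+O(n^2\ell)$, Eq. (12) follows. ∎

## 5 Electron-hole gas. Lower bound

**Theorem 2.** *Under condition (3) there is $\lambda$, depending only on the mass ratio, such that all neutral states of mean density $n(1+o(1))$ satisfy*

$$\liminf_{V\to\infty}\frac{\langle H\rangle+\lambda\langle\mathcal C\rangle}{\langle N\rangle}\ge-\varepsilon+\frac{2\pi\hbar^2an}M\,(1-o(1))\qquad(n\to0).\tag{17}$$

In an uncorrelated gas of excitons $\langle\mathcal C\rangle/N\sim n^2\ell^6=n^{7/5}$, so the added term is negligible. No pairing, nodal surface or condensation is assumed.

**Identification of excitons.** Put $s=b/8$ and $\ell_1=\ell/100$. For each neutral set $\Gamma$ of two or four carriers, let $d_\Gamma$ be its bond length, given by $d$ for four carriers. Let $D_\Gamma$ be its distance from the other carriers. Let $D'_\Gamma$ be the smallest radius of a ball that is centered on one of its members and contains three like carriers.

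Accept $\Gamma$ with amplitude $\sin\vartheta_\Gamma$, where

$$\vartheta_\Gamma=\frac\pi2\,\zeta\Big(\frac{2d_\Gamma}b\Big)\,\zeta\Big(\frac{\operatorname{diam}\Gamma}{4\ell_1}\Big)\Big[1-\zeta\Big(\frac{D_\Gamma}{\ell_1}\Big)\Big]\Big[1-\zeta\Big(\frac{D'_\Gamma}{40\ell_1}\Big)\Big].$$

Merge all outcomes with the same union $A$ of accepted sets, and let $J$ be the remaining carriers. Accepted sets are nested or disjoint. Hence $A$ consists of excitons with bonds shorter than $b$, each with at most one other within $30\ell_1$. All of them are farther than $\ell_1$ from $J$.

Call a carrier *safe* if no crowded carrier and no member of a charged group lies within $10\ell_1$. Its neighborhood then contains one or two excitons with bonds at most $3s<b/2$. Its own exciton is accepted with certainty unless the second lies within $2\ell_1$, and in that case their union is accepted with certainty.

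At most four uncrowded carriers lie within $10\ell_1$ of any point, and a group with an uncrowded member has at most four members. The number of unsafe carriers, and hence $\mathcal N_J$, is therefore at most $C(\mathcal C+\mathcal Z)$.

Uncertain decisions on sets of safe carriers cannot change $A$, and may be left out of (4). Each carrier belongs to a bounded number of sets with $\vartheta_\Gamma>0$. The localization error is thus at most $Cb^{-2}(\mathcal C+\mathcal Z)$.

Now apply Lemma 1 to $J$, using $\mathcal Z=\mathcal Z_J+\mathcal Z_A$. For small fixed $\theta$ and large $\lambda$,

$$K_J+\lambda\mathcal C-(\text{localization error})\ge\theta\mathcal N_J+c\|\mathbf E_J\|^2-C\theta\mathcal Z_A.\tag{18}$$

**Long-range forces.** By (9) we can choose $L\in[\sqrt\ell,2\sqrt\ell]$ with $\omega(L)\lesssim L^{-3}$. Two excitons of $A$ at distance $R<L$ form a *double*, and the others are *singles*. We divide the integration region accordingly. Let $N_d$ count the doubles, and put $N_Q=\sum_iQ_i$ over the singles.

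Following Onsager [23], smear the carriers of singles over balls of radius $L/4$, and all other carriers over balls of radius $\ell_1/4$. This leaves the interactions between different singles, doubles and $J$ unchanged.

The smeared charge of an exciton is $-\nabla\cdot\mathbf P$, where $\mathbf P$ is its smeared bond dipole. Two polarizations interact by $4\pi(\mathbf P,\Pi\mathbf P')$, with $\Pi$ the orthogonal projection on gradient fields.

The polarizations of different doubles have disjoint supports. Their total field therefore obeys $\|\mathbf E_d\|^2\lesssim b^2\ell^{-3}N_d$, and so does the sum of their self-energies. Their interaction with each other and with $J$ is at least $-\frac c2\|\mathbf E_J\|^2-Cb^2\ell^{-3}N_d$.

For a single, set $\mathbf P_i=0$ when $r_i\ge b$. By Newton's theorem we may replace $\mathbf P_i$ by $\mathbf p_i=\mathbf P_i-\langle\phi|\mathbf P_i|\phi\rangle$. These fields are supported in disjoint balls $\Omega_i$ of radius $L/3$ about the centers. Since $\langle\phi|\mathbf p_i|\phi\rangle=0$,

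$$\mathbf p_i=\mathbf A_i+\mathbf A_i^\dagger,\qquad\mathbf A_i=(1-\tfrac12Q_i)\,\mathbf p_iQ_i,\qquad Y:=\sum_i\|\mathbf A_i\Psi\|^2\lesssim\frac{b^2}{L^3}\langle N_Q\rangle,$$

where the norms include the integral over the field point.

The coupling of the singles to $\mathbf E_J+\mathbf E_d$ is at most $2\sqrt Y\|(\mathbf E_J+\mathbf E_d)\Psi\|$ in modulus. Among the singles, the terms $\mathbf A_i^\dagger\mathbf A_j$ sum to at least $-CY$, because $0\le\Pi\le1$. The terms $\mathbf A_i\mathbf A_j$ and their adjoints are bounded in modulus by $C\sqrt{YY'}$, where

$$Y'=\sum_i\Big\|\mathbf 1_{\Omega_i}\Pi\sum_{j\ne i}\mathbf A_j^\dagger\Psi\Big\|^2\le4Y+CL^3b^2\Big\langle\sum_{i\ne j}R_{ij}^{-6}\Big\rangle.$$

To check the last inequality, let $O_j$ be a component of $\Pi\mathbf A_j$ at a point of $\Omega_i$. It acts only on $\mathbf r_j$ and has norm $O(b/R_{ij}^3)$. Now use $\|\sum O_j^\dagger\Psi\|^2=\|\sum O_j\Psi\|^2+\sum\langle[O_j,O_j^\dagger]\rangle$.

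Altogether, these interactions are at least

$$-\tfrac14\varepsilon N_Q-c\|\mathbf E_J\|^2-L^{-4}N_d-Cb^4\sum_{\rm singles}R_{ij}^{-6}.\tag{19}$$

The field term is paid by (18). The internal energy $\frac34\varepsilon N_Q$ pays for the first term. It also pays for the singles in $C\theta\mathcal Z_A$, because $\mathbf 1_{r>s}\le2Q+Ce^{-cs}$.

**Energy of a double.** We need a version of Dyson's lemma [9] for four fermions. Fix a small $\tau>0$ and a smooth radial $U\ge0$ of integral 1, supported in $1/2\le R\le1$. Put

$$\eta=\frac{8\pi a(1-\tau)}{\tau L},\qquad j(R)=\cos\left[\tfrac\pi2\zeta(R/\sqrt L)\right].$$

We claim that, for small $n$ and every antisymmetric $\Psi$ supported in $d\le b$,

$$q_L(\Psi)\ge\eta\int_{R<L}\Big[2\|\nabla_R(j\Psi)\|^2+\frac\tau{L^2}U\Big(\frac RL\Big)\|\Psi\|^2\Big]d^3R+\int_{R<L}\Big(\frac2{L^4}+c_1\mathbf 1_{d>s}\Big)|\Psi|^2dz,\tag{20}$$

with $c_1>0$ independent of $\tau$.

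Write $\Psi=\nu\psi+\Theta$, choosing the number $\nu$ so that $\langle\phi\phi,\Theta\rangle$ has zero mean on the sphere $R=L$. Define

$$\mathcal D=\int_{R<L}\Big[\Big(\frac1{1+|z|^2}+\mathbf 1_{d>s}\Big)|\Theta|^2+\mathbf 1_{R>\sqrt L}|\nabla_R\Theta|^2\Big]dz.$$

Split $\Theta$ by (4), with an angle linear in $\ln R$ between $L^{1/4}$ and $L^{1/2}$. The error is $O(\mathcal D/\ln^2L)$. The inner part extends by zero, so (3) and (6) apply to it.

Write the outer part as $y(\mathbf R)\phi\phi+\Theta_\perp$. Its internal energy is at least $\frac12\varepsilon\|\Theta_\perp\|^2-Cb^4R^{-6}|y|^2$. Since $y$ has zero mean on the boundary, $\int|\nabla y|^2\ge c\int|y|^2/R^2$, and this absorbs the negative term. Together these bounds give $q_L(\Theta)\ge c_2\mathcal D$.

Green's formula gives $q_L(\psi)=8\pi L^2ff'=8\pi a+o(1)$ and $q_L(\psi,\Theta)=2\oint\langle\partial_R\psi,\Theta\rangle$. On the sphere, $\partial_R\psi=f'\phi\phi+O(L^{-3})$ and $\oint\|\Theta\|^2\lesssim L\mathcal D$. The cross term is therefore $O(L^{-3/2}\sqrt{\mathcal D})$, and

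$$q_L(\Psi)\ge(8\pi a-o(1))|\nu|^2+(c_2-o(1))\mathcal D.$$

On the right of (20), the gradient integral is $O(\sqrt L|\nu|^2+\mathcal D)$ and is multiplied by $\eta=O(1/L)$. Also $\int|\Theta|^2\lesssim L^2\mathcal D$, and $\psi$ is negligible for $d>s$. The right side is thus at most

$$[8\pi a(1-\tau)+o(1)]\,|\nu|^2+(2c_1+o(1))\,\mathcal D.$$

This proves (20) with $c_1=c_2/4$.

A double contains charged groups only if $d>s$. For small $\theta$, the last term of (20) therefore pays for the rest of $C\theta\mathcal Z_A$.

**Reduction to bosons.** Keep each double with amplitude $j(R)$, and otherwise make it a spectator. The kept excitons are at least $\sqrt L$ apart, so their pairing is unique. Take the norm of the wave function over bonds, spectators and $J$. The result is a symmetric function of the centers, and taking the norm does not increase their kinetic energy.

Measure the centers in units of $L$, and put $H_\tau=-\sum_i\nabla_i^2+\tau\sum_{i<j}U(R_{ij})$. Equations (18)–(20) give

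$$\langle K+\lambda\mathcal C\rangle\ge\frac\eta{L^2}\langle H_\tau\rangle-\frac{Cb^4}{L^6}\Big\langle\sum_{i:\,\varrho_i\ge1}\varrho_i^{-6}\Big\rangle+\theta\langle\mathcal N_J\rangle+\frac{\langle N_d\rangle}{L^4},\tag{21}$$

where $\varrho_i$ is the nearest-neighbor distance. We used that the centers $j$ with $\varrho_j\ge\varrho_i$ are at least $\varrho_i$ apart, so that their sum of $R_{ij}^{-6}$ is $O(\varrho_i^{-6})$.

The potential $\tau U$ is fixed and repulsive, with scattering length $a_\tau=\tau/8\pi+O(\tau^2)$. Two results of Lieb and Yngvason [10] apply to it:

- $H_\tau\ge a_\tau\sum_iF(\varrho_i)$ for every $F\ge0$ that vanishes below 1 and satisfies $\int F\varrho^2d\varrho\le1$.
- The thermodynamic energy density of $H_\tau$ at density $\rho\to0$ is $4\pi a_\tau\rho^2(1+o(1))$.

The first shows that the negative term in (21) is a vanishing fraction of the preceding one.

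We may suppose $\langle K+\lambda\mathcal C\rangle\le4\pi an^2V$, since otherwise there is nothing to prove. Then (21) gives $\langle\mathcal N_J+N_d\rangle\lesssim L^4n^2V=o(n)V$. The kept excitons thus have mean scaled density $nL^3(1+o(1))$, which tends to zero.

Filling space with separated copies of the cube shows that their energy is at least the thermodynamic one. Convexity accounts for fluctuations in their number. The second result now yields

$$\liminf_{V\to\infty}\frac{\langle K+\lambda\mathcal C\rangle}V\ge4\pi\eta La_\tau n^2(1-o(1))=4\pi an^2\,(1-O(\tau)-o(1)).$$

Letting $n\to0$ and then $\tau\to0$ proves (17). ∎

## 6 Conclusions

The equation of state observed for equal masses in Ref. [7] holds as a rigorous upper bound, through the LHY term, for every mass ratio that satisfies (3). The same fermionic state reproduces the Bogoliubov depletion. Carrier exchange and van der Waals forces enter both formulas only through $a$.

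The two theorems together determine the lowest energy among states whose fraction of crowded carriers is $o(n)$. It equals $-\varepsilon+2\pi\hbar^2an/M+o(n)$ per exciton, so the Pauli contribution of Keldysh and Kozlov is entirely contained in the scattering length. The true ground state either obeys this formula or has far more three-exciton encounters than an uncorrelated gas.

If no cluster of excitons binds, then $K\ge0$ for neutral systems, and Theorem 1 alone gives $0\le E/N+\varepsilon\le Cn$. This excludes the Fermi-type terms $n^{1/3}$ and $n^{2/3}$ considered in Ref. [7].

Condition (3) still rests on four-body numerical evidence. We have not proved a lower bound at LHY order, nor the absence of larger bound clusters. The condensate fraction (12) is established for the constructed state, not for the exact ground state.
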